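# Power-bounded operators on Hilbert space: the true size of the logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a power-bounded Hilbert space operator $T$, Peller proved $\|f(T)\|\lesssim \log N\,\|f\|_\infty$ for polynomials of degree $N$, and Nikolski proved $|\det T|\,\|T^{-1}\|\lesssim\log N$ in dimension $N$. We show that neither bound is sharp. For every fixed power bound $M>1$, the correct order in both problems is $\log N\cdot\exp(-\Theta(\log^*N))$, where $\log^*$ is the iterated logarithm. In contrast, Nikolski's logarithmic bound for Besov capacity is sharp. We also show that Bourgain's $\log N$ bound for the similarity constant of polynomially bounded matrices is sharp up to a factor $\log\log N$.

## 1. Introduction

Logarithms are to base 2, and $\log^*x$ is the number of times $\log$ must be applied to $x$ to obtain a number at most 1. Let $PB(M)$ be the class of Hilbert space operators with $\|T^k\|\le M$ for all $k\geq0$. With $\|\cdot\|_\infty$ the supremum norm on the unit circle $\mathbb T$, put
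$$\Phi_M(N)=\sup\{\|f(T)\|:\ T\in PB(M),\ f\in\mathbb C[z],\ \deg f\le N,\ \|f\|_\infty\le1\},$$
$$\Sigma_M(N)=\sup\{|\det T|\,\|T^{-1}\|:\ T\in PB(M)\text{ an invertible }N\times N\text{ matrix}\}.$$
Both equal 1 when $M=1$.

### Previous results

Peller's Besov functional calculus [Pe] gives $\Phi_M(N)\le CM^2\log N$. Lacunary examples of Foguel–Lebow type [Fo, Le] give the lower bound $\sqrt{\log N}$. Tadmor–Ritt operators give $(\log N)^\delta$ for each $\delta<1$, with a power bound depending on $\delta$; see [Vi] and [Sw, §5].

Determining $\Sigma_M$ is Schäffer's problem for power-bounded matrices. His original problem [Sc], for contractions on arbitrary normed spaces, has the answer $(1+o(1))\sqrt{eN}$ [HSZ]. Nikolski [Ni] proved $\Sigma_M(N)\le C_M\log N$ by combining Peller's calculus with the case $q=1$ of his estimate
$$\prod_{\lambda\in Z}|\lambda|\cdot \operatorname{cap}_q(Z)\le C(\log N)^{1/q}.\tag{1.1}$$
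Here $Z$ consists of at most $N$ nonzero points of the unit disc, and
$$\operatorname{cap}_q(Z)=\inf\{\|f\|_{B^0_{\infty,q}}: f(0)=1,\ f|_Z=0\}.$$

Baranov, Hartz, Kayumov and Zarouf [BHKZ] showed that (1.1) is sharp up to a factor $\log\log N$. They record the sharpness of the logarithm as open, both for capacities and for matrices [BHKZ, §2.2]. A lower bound for the capacity does not produce Hilbert space matrices, and I know of no earlier proof that $\Sigma_M(N)$ is unbounded for fixed $M$.

### New results

**Theorem 1.** *For every $M>1$ there are $a,b,c,C>0$ such that, for all $N\ge2$,*
$$c\,\frac{\log N}{e^{\,b\log^*N}}\ \le\ \Phi_M(N),\ \Sigma_M(N)\ \le\ C\,\frac{\log N}{e^{\,a\log^*N}}.$$

Thus both quantities are $o(\log N)$, yet both eventually exceed $\log N/\log\log\cdots\log N$ for any fixed number of logarithms in the denominator. The Besov calculus cannot detect this gain, as the next theorem shows.

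**Theorem 2.** *For $1\le q<\infty$ and large $N$ there is a set $Z$ of at most $N$ points with $\prod_{\lambda\in Z}|\lambda|=1/e$ and $\operatorname{cap}_q(Z)\ge c_q(\log N)^{1/q}$. So (1.1) is sharp.*

A noncommutative version of our construction applies to the finite-dimensional Halmos problem. Write
$$\operatorname{Sim}(T)=\inf\{\|Y\|\|Y^{-1}\|:\|Y^{-1}TY\|\le1\}.$$
Bourgain [Bo] proved that an $N\times N$ matrix with $\|f(T)\|\le M\|f\|_\infty$ for all polynomials $f$ satisfies $\operatorname{Sim}(T)\le CM^4\log N$. The best earlier lower bound known to me is Pisier's $c_M\sqrt{\log N}$ [Pi].

**Theorem 3.** *For every $M>1$ and all large $N$ there is an $N\times N$ matrix $T$ with $\|f(T)\|\le M\|f\|_\infty$ for all polynomials $f$ and*
$$\operatorname{Sim}(T)\ge c_M\frac{\log N}{\log\log N}.$$

So the exponent of the logarithm in Bourgain's theorem is optimal. We do not decide whether $\log\log N$ can be removed, nor do we find the best $a,b$ in Theorem 1.

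Several ingredients are borrowed. Triangular operators with a derivation in the corner go back to [Fo, Pe, Pi]. Dilated Blaschke products and quotient models are used as in [Ni], and the duality approach to capacities follows [BHKZ]. Averaging over dyadic grids is as in [GJ]. Section 6 uses the mutually unbiased bases of [WF] and the trace test of [Pi].

**Notation.** Integrals without an indicated measure are over $\mathbb T$ with respect to normalized Lebesgue measure, and $|F|$ is the measure of $F$. Dyadic arcs of generation $k$ have measure $2^{-k}$. We put $r_k=\exp(-2^{-k})$. Implicit constants may depend on $M$ in Section 3 and on $q$ in Section 5. In Sections 4 and 6 they are absolute.

## 2. A reduction

We first show that
$$\Sigma_M(N)\le e\,(3\Phi_M(N^2)+M).\tag{2.1}$$
Let $T\in PB(M)$ be invertible with eigenvalues $\lambda_1,\dots,\lambda_N$. Put $r=e^{-1/N}$, let $B$ be the Blaschke product with zeros $r\lambda_i$, and let $g=(B(0)-B)/z$. By Cayley–Hamilton, $B(rT)=0$. Hence $rT\,g(rT)=B(0)$, and
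$$|\det T|\|T^{-1}\|\le e\|g(rT)\|.$$
We have $\|g\|_\infty\le2$. The moduli of the Taylor coefficients of $g(rz)$ beyond degree $N^2$ sum to at most $\sum_{k>N^2}r^k\le1$. Truncating at degree $N^2$ gives (2.1).

Since $\Phi_M$ is nondecreasing, Theorem 1 follows from the upper bound for $\Phi_M$ and the lower bound for $\Sigma_M$.

## 3. The upper bound

Fix a smooth even function $\chi$ equal to 1 on $[-1,1]$ and to 0 outside $(-2,2)$. Let $S_k$ be the Fourier multiplier $\chi(n/2^k)$. Put $\Delta_0=S_0$ and $\Delta_k=S_k-S_{k-1}$. For $k\ge1$, let $\Delta_k^\pm$ be the positive and negative frequency parts of $\Delta_k$. These operators are uniformly bounded on $L^1$ and $L^\infty$.

We use two classical Littlewood–Paley estimates (see [St]). For $g\in H^1$, $f\in L^\infty$ and any arc $J$,
$$\sum_k\|\Delta_kg\|_1^2\lesssim\|g\|_1^2,\qquad \sum_{2^{-k}\le|J|}\int_J|\Delta_kf|^2\lesssim|J|\,\|f\|_\infty^2.\tag{3.1}$$
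A family $\mathcal B$ of dyadic arcs is *$\gamma$-Carleson* if $\sum_{I\in\mathcal B,\,I\subset J}|I|\le\gamma|J|$ for all dyadic $J$. Integrating over level sets then gives, for $c_I\ge0$,
$$\sum_{I\in\mathcal B}c_I|I|\le\gamma\int\sup_{I\in\mathcal B}c_I1_I.\tag{3.2}$$

**Proposition 4.** *There is $c=c(M)>0$ such that, for $T\in PB(M)$, integers $L\ge1$ and polynomials $f$ with $\|f\|_\infty\le1$,*
$$\Big\|\sum_{L<k\le2L}(\Delta_kf)(T)\Big\|\lesssim L\,e^{-c\log^*L}.$$

Summing over $L=1,2,4,\dots$ up to $\log N$ gives the upper bound for $\Phi_M(N)$. Indeed, $S_1f$ and the terms with $L\le\sqrt{\log N}$ contribute $O(\sqrt{\log N})$. For large $N$, the other terms have $\log^*L\ge\log^*N-2$.

To prove the proposition, we may assume that $T$ has spectral radius less than 1, by replacing it with $\rho T$ and letting $\rho\uparrow1$. Fix unit vectors $x,y$.

In this section the dyadic grid is rotated by a uniformly random angle. We write $\mathbb E$ for the mean over that angle, and $E_k$ for the operator of averaging over the arcs of generation $k$.

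### 3.1. A majorant

Put $U(z)=(1-\bar zT)^{-1}$ and
$$\lambda_k(\zeta)=2^{-k}\big(\|U(r_k\zeta)x\|^2+\|U(r_k\zeta)^*y\|^2\big).$$
Let $\phi(\zeta)=\sum_{n\ge0}\langle T^nx,y\rangle\bar\zeta^n$, and put $\phi_k=(S_{k+2}-S_{k-2})\phi$ for $k\ge2$.

**Lemma 5.** *We have $\|\lambda_k\|_1\lesssim1$ and $|\phi_k|\lesssim\lambda_k$. There is $K=K(M)$ such that $E_b\lambda_k\le K\lambda_b$ whenever $0\le b\le k$.*

*Proof.* By Parseval's identity, for every vector $v$,
$$2^{-k}\int\|U(r_k\xi)v\|^2\lesssim\|v\|^2,\tag{3.3}$$
and likewise for $U^*$. This bounds $\|\lambda_k\|_1$.

Let $\pi_b(\zeta,\xi)=2^b(1+2^b|\zeta-\xi|)^{-2}$. For $k\geq b$ put $z=r_b\zeta$, $w=r_k\xi$ and $v=U(z)x$. Then
$$\bar w\,U(w)x=\bar zv+(\bar w-\bar z)U(w)v,\qquad \pi_b|w-z|^2\le2^{-b}.$$
Hence $\pi_b\|U(w)x\|^2\lesssim\pi_b\|v\|^2+2^{-b}\|U(w)v\|^2$. Multiply by $2^{-k}$, integrate in $\xi$, and use (3.3). Together with the same argument for $U^*y$, this gives
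$$\int\pi_b(\zeta,\cdot)\lambda_k\lesssim\lambda_b(\zeta).\tag{3.4}$$
In particular $E_b\lambda_k\le K\lambda_b$.

Finally, the function
$$2^{-k}\langle U(r_k\zeta)^2x,y\rangle=2^{-k}\sum_n(n+1)r_k^n\langle T^nx,y\rangle\bar\zeta^n$$
is bounded in modulus by $\lambda_k$. We obtain $\phi_k$ by multiplying its $n$th term by $G_k(n/2^k)$, where
$$G_k(t)=1_{t>0}\,\big(\chi(t/4)-\chi(4t)\big)\frac{e^t}{t+2^{-k}}.$$
The $G_k$ are uniformly smooth and supported in $[1/4,8]$. The corresponding kernels are therefore $O(\pi_k)$, and (3.4) with $b=k$ gives $|\phi_k|\lesssim\lambda_k$. ∎

Consequently, if a polynomial $g$ has its frequencies in $[2^{k-1},2^{k+2}]$, then
$$\langle g(T)x,y\rangle=\int g\phi_k,\qquad\text{and hence}\qquad\|g(T)\|\lesssim\|g\|_\infty.\tag{3.5}$$

Put $p_k=\Delta_kf$ and $\sigma_k=p_k\phi_k$ for $L<k\le2L$, and $p_k=\sigma_k=0$ for all other integers $k$. We must estimate $\sum_k\int\sigma_k$. Since $\|\sigma_k\|_1\lesssim1$, we may assume that $L$ is large.

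### 3.2. Carleson families carry little of the sum

The next lemma is a quantitative form of the F. and M. Riesz theorem.

**Lemma 6.** *For every trigonometric polynomial $\tau$ and integers $b,\ell\ge1$,*
$$\mathbb E\Big\|\max_{b\le a<b+\ell}|E_a\tau|\Big\|_1\lesssim\sqrt\ell\,A,\qquad\text{where } A=\|\tau\|_1+\sum_{a=b}^{b+\ell}\|\Delta_a^-\tau\|_1.$$

*Proof.* The function
$$g=\sum_{a=b}^{b+\ell}\Delta_a^+\tau=(S_{b+\ell}-S_{b-1})\tau-\sum_{a=b}^{b+\ell}\Delta_a^-\tau$$
is analytic and satisfies $\|g\|_1\lesssim A$. Also $\Delta_ag=\Delta_a^+\tau$ for $b<a<b+\ell$. By (3.1) and Cauchy–Schwarz,
$$\sum_{a=b}^{b+\ell}\|\Delta_a\tau\|_1\lesssim\sqrt\ell\, A.$$

Next, for $h=\Delta_c\tau$ we have
$$\mathbb E\|(E_{a+1}-E_a)h\|_1\lesssim2^{-|a-c|}\|h\|_1.$$
For $c\le a$ this follows from $\|h-E_ah\|_1\lesssim2^{-a}\|h'\|_1$ and Bernstein's inequality. For $c>a$, the function $h$ has a periodic primitive $H$ with $\|H\|_1\lesssim2^{-c}\|h\|_1$. Express the averages of $h$ through the values of $H$ at the grid points. This gives $\mathbb E\|E_ah\|_1\lesssim2^a\|H\|_1$, and similarly for $E_{a+1}$.

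Bound the maximum by $|E_b\tau|+\sum_{b\le a<b+\ell}|(E_{a+1}-E_a)\tau|$, and sum over $a$ and $c$. The indices $c\notin[b,b+\ell]$ contribute $O(\|\tau\|_1)$, and the others contribute $O(\sqrt\ell A)$. ∎

**Lemma 7.** *Let $\ell\ge2$ be an integer with $\ell^22^{\ell^2}\le L/10$. There is an integer $D\in(\ell^2,\ell^22^{\ell^2}]$, independent of the grid, with the following property. Put*
$$\tau_b=\frac1D\sum_{s=D}^{2D-1}\sigma_{b+s}.$$
*Suppose a $\gamma$-Carleson family is given in each grid, with $\gamma\geq1$. Let $\beta_b$ be the indicator of the union of its arcs of generation $b$. Then*
$$\mathbb E\sum_b\int\beta_b|E_b\tau_b|\lesssim\gamma L/\sqrt\ell.$$

*Proof.* For $D$ a power of two, put
$$u_b=\frac1D\sum_{s=D}^{2D-1}p_{b+s},\qquad\delta_b=\|u_b(T)x-u_{b-3D}(T)x\|.$$
The sum telescopes, so $\|u_b\|_\infty\lesssim1/D$.

The vector sequence defining $\delta_b$ is obtained from $(p_k(T)x)_{k\in\mathbb Z}$ by a convolution. Its symbol is $O(\min(D|t|,1/(D|t|)))$ on $[-\pi,\pi]$. The squares of these symbols have bounded sum over all powers of two. By Plancherel's theorem and (3.5),
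$$\sum_D\sum_b\delta_b^2\lesssim\sum_k\|p_k(T)x\|^2\lesssim L.$$
There are $\ell^2$ powers of two in the stated range, so one of them satisfies $\sum_b\delta_b^2\lesssim L/\ell^2$. Fix it. Only indices $b\in(L/2,2L)$ matter below, and over these $\sum_b\delta_b\lesssim L/\ell$.

We claim that
$$\|\Delta_a^-\tau_b\|_1\lesssim\delta_b+1/D\qquad(b\le a\le b+\ell).\tag{3.6}$$
Take $\|h\|_\infty\le1$ and put $g=\Delta_a^+h$. Since $a\le b+D$, we may apply (3.5) to each product $gp_{b+s}$. This gives
$$\int h\,\Delta_a^-\tau_b=\int g\tau_b=\langle g(T)u_b(T)x,y\rangle.$$
Both $g$ and $gu_{b-3D}$ have frequencies in $[2^{a-1},2^{a+2}]$. So (3.5) gives $\|g(T)\|\lesssim1$ and $\|(gu_{b-3D})(T)\|\lesssim1/D$. This proves (3.6).

For $b\le a<b+\ell$ we have $\|\tau_a-\tau_b\|_1\lesssim\ell/D\le1/\ell$. By (3.2),
$$\sum_a\int\beta_a|E_a\tau_a|=\frac1\ell\sum_b\sum_{a=b}^{b+\ell-1}\int\beta_a|E_a\tau_a|\lesssim\frac L\ell+\frac\gamma\ell\sum_b\Big\|\max_{b\le a<b+\ell}|E_a\tau_b|\Big\|_1.$$
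By Lemma 6 and (3.6), the last sum has mean $\lesssim\sqrt\ell\sum_b(1+\ell\delta_b)\lesssim\sqrt\ell\,L$. ∎

### 3.3. Proof of Proposition 4

The sum $\sum_k\int\sigma_k$ comes from arcs where $f$ oscillates. By Lemma 7, we may keep only the contributions with suitable ancestors far from all oscillation. By Lemma 5, these ancestors carry a fixed proportion of additional $\lambda$-mass. We repeat this argument on a tower of scales.

**Parameters.** Let $W=\lfloor\frac14\log^*L\rfloor$, $\varepsilon=2^{-W}$ and $R_0=0$. For $j=1,\dots,W$:

- put $\ell_j=4^{R_{j-1}}\varepsilon^{-8}$;
- let $D_j$ be given by Lemma 7 with $\ell=\ell_j$;
- put $R_j=R_{j-1}+2D_j$.

To see that this is legitimate, write $X_j=R_j+4W$. Then $\ell_j=4^{X_{j-1}}$, and
$$X_j\le X_{j-1}+2\ell_j^22^{\ell_j^2}\le2^{2^{2^{X_{j-1}}}}.$$
So all these numbers have $\log^*$ at most $3W+\log^*(4W)$. For large $L$ they are smaller than $L/10$. Note also that $D_{j+1}\ge2D_j/\varepsilon$.

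**Carleson families.** Call an arc $I$ of generation $k$ *active* if $\sup_I|p_k|>\varepsilon$. Bernstein's inequality then gives $\int_I|p_k|^2\gtrsim\varepsilon^3|I|$. By (3.1), the active arcs form an $O(\varepsilon^{-3})$-Carleson family.

Let $\mathcal B_j$ consist of the arcs that contain an active arc at most $R_j$ generations below them. This family is $O(2^{R_j}\varepsilon^{-3})$-Carleson. Let $\beta_{j,k}$ be the indicator of the union of its arcs of generation $k$. It is zero unless $L/2<k\le2L$, and
$$\beta_{j-1,k+s}\le\beta_{j,k}\qquad(0\le s\le2D_j).\tag{3.7}$$

**Cut-offs.** For $k\in\mathbb Z$ define $F_{W,k}=1$ and, recursively,
$$F_{j-1,k}=\frac1{D_j}\sum_{s=D_j}^{2D_j-1}(1-\beta_{j-1,k-s})F_{j,k-s}.\tag{3.8}$$
Then $0\le F_{j,k}\le1$, and $F_{j,k}$ is constant on arcs of generation $\max(k,0)$. For $j<W$, it is a moving average of length $D_{j+1}$ in the index $k$. Therefore
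$$|F_{j,k}-F_{j,k-s}|\le\varepsilon\qquad(0\le s\le2D_j,\ 1\le j\le W).\tag{3.9}$$
Define
$$\Gamma_j=\sum_k\int F_{j,k}\sigma_k,\qquad\mu_j=\sum_k\int\beta_{j,k}F_{j,k}\lambda_k.$$
The quantity to be estimated is $\Gamma_W$, which does not depend on the grid. By Lemma 5 and the definition of active arcs,
$$|\Gamma_0|\lesssim\mu_0+\varepsilon L,\qquad\mu_W\lesssim L.\tag{3.10}$$

**The sums $\Gamma_j$ hardly change.** Let $\tau_b$ be formed with $D=D_j$. By (3.8) and (3.9),
$$\Gamma_j-\Gamma_{j-1}=\sum_b\int\beta_{j-1,b}F_{j,b}\,E_b\tau_b+O(\varepsilon L).$$
Since $2^{R_{j-1}}\varepsilon^{-3}/\sqrt{\ell_j}=\varepsilon$, Lemma 7 gives
$$\mathbb E|\Gamma_j-\Gamma_{j-1}|\lesssim\varepsilon L.\tag{3.11}$$

**The masses $\mu_j$ grow geometrically.** Put
$$A_j=\sum_b\int(\beta_{j,b}-\beta_{j-1,b})F_{j,b}\lambda_b.$$
By (3.7), $(1-\beta_{j-1,b})\beta_{j-1,b+s}\le\beta_{j,b}-\beta_{j-1,b}$ for $0\le s\le 2D_j$. Insert (3.8) into $\mu_{j-1}$ and use Lemma 5:
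$$\mu_{j-1}\le\sum_b\frac1{D_j}\sum_{s=D_j}^{2D_j-1}\int(\beta_{j,b}-\beta_{j-1,b})F_{j,b}\,E_b\lambda_{b+s}\le KA_j.$$
On the other hand, (3.8) and (3.9) give $F_{j-1,k}\le F_{j,k}+\varepsilon$. Hence $\mu_{j-1}\le\mu_j-A_j+O(\varepsilon L)$. Combining the two inequalities,
$$(1+1/K)\mu_{j-1}\le\mu_j+O(\varepsilon L).$$
Iterating this and using (3.10) and (3.11), we obtain
$$|\Gamma_W|\lesssim\big((1+1/K)^{-W}+W2^{-W}\big)L.$$
This proves Proposition 4. ∎

## 4. The lower bound

Fix $M>1$ and the standard dyadic grid. For a linear functional $\Lambda$ on polynomials, let $\|\Lambda\|_M$ be the infimum of $\|x\|\|y\|$ over all representations
$$\Lambda(f)=\langle f(T)x,y\rangle,\qquad T\in PB(M).$$
Direct sums show that $\|\cdot\|_M$ is subadditive. Multiplication by $\zeta$ on $L^2(F)$ shows that $f\mapsto\int_Ff$ has norm at most $|F|$.

For an arc $I$ with centre $\zeta_I$, put $z_I=e^{-|I|}\zeta_I$, and let $f_I$ be the mean of $f$ over $I$. Join the endpoints of $I$ by the path consisting of two radial segments and the arc $e^{-|I|}I$. On this path $|dz/z|$ has mass $(2+2\pi)|I|$. Let $\omega_I$ be its normalization to a probability measure. Cauchy's theorem for $f(z)/z$ gives
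$$|f_I|\le2\int|f|\,d\omega_I.\tag{4.1}$$

**Lemma 8.** *There is $A=A(M)\geq1$ with the following property. Let $F$ be a nonempty union of arcs of generation $a$, let $n\ge2$ be a power of two, and let $W=\log^*n$. Then $F$ contains a family $\mathcal I$ of disjoint dyadic arcs, of generations at most $a+(W+1)n$ and of total measure at least $|F|/(W+1)$, such that*
$$\Lambda_{\mathcal I}(f)=\sum_{I\in\mathcal I}|I|\big(f_I-f(z_I)\big)\quad\text{satisfies}\quad\|\Lambda_{\mathcal I}\|_M\le\frac{A^W|F|}n.$$

*Proof.* **Step 1: a tree of scales.** Put $H_0=\log n$ and $H_j=\lceil\log H_{j-1}\rceil$. This sequence decreases strictly and reaches $H_W=0$. Put $h_j=H_{j-1}-H_j$ for $1\le j\le W$, and $h_0=h_{W+1}=0$. Define
$$\ell_{W+1}=1,\qquad\ell_j=h_j+2^{h_{j+1}}\ell_{j+1}.$$
Since $h_j\le2^{H_j}$, we have $\ell_0/n=1+\sum_{j=1}^Wh_j2^{-H_j}\le W+1$.

The vertices of depth $j$ in our tree are integer intervals $v=(a_v,b_v]$ of length $\ell_j$. The root is $(a,a+\ell_0]$. The first $h_j$ integers of $v$ form its *header*. For $j\le W$, the rest of $v$ is cut into $2^{h_{j+1}}$ intervals of length $\ell_{j+1}$, which are its children. There are $n$ leaves, all of depth $W+1$.

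Identify $\mathbb T$ with $[0,1)$. Let $\mathcal A_v$ consist of the arcs of generation $a_v$ in $F$ whose binary digits vanish at all positions in the headers of the proper ancestors of $v$. For $I\in\mathcal A_v$, with $v$ of depth $j$, let $I^*$ be its first subarc of generation $a_v+h_j$.

If $w$ is a child of $v$, then $\mathcal A_w$ consists of all arcs of generation $a_w$ inside these $I^*$. If $v$ is a leaf, then $\mathcal A_v$ has total measure $|F|/n$.

Let $\mathcal I$ be the family of maximal arcs in $\bigcup_{v\text{ leaf}}\mathcal A_v$. To estimate its measure, choose a uniform random point of $F$. Call a vertex *open* if the digits of the point vanish on its header. The headers are disjoint, so these events are independent. The point is covered by $\mathcal I$ exactly when an open path joins the root to a leaf.

Let $s_j$ be the probability that a given vertex of depth $j$ is joined to a leaf through open descendants. Then $s_W=1$, and
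$$s_{j-1}=1-(1-2^{-h_j}s_j)^{2^{h_j}}\ge1-e^{-s_j}\ge\frac{s_j}{1+s_j}.$$
Hence $s_0\ge1/(W+1)$, as required.

**Step 2: seminorms.** For $I\in\mathcal A_v$ define a probability measure $\omega_{v,I}$ as follows. If $v$ is a leaf, it is $\omega_I$. Otherwise it is the harmonic measure of the disc $\{|z|<r_{b_v}\}$ at $z_{I^*}$. With averages taken over $I\in\mathcal A_v$, put
$$\alpha_v(g)^2=\operatorname{avg}|g(z_I)|^2,\qquad e_v(g)^2=\operatorname{avg}\int|g|^2d\omega_{v,I},$$
$$d_v(g)^2=\operatorname{avg}\int|g-g(z_I)|^2d\omega_{v,I}.$$
Clearly $e_v\le\alpha_v+d_v$. We need two further facts.

First, there is an absolute $K\ge1$ with
$$\alpha_w(g)\le Ke_v(g)\quad\text{whenever }w\text{ is a child of }v.\tag{4.2}$$
Indeed, if $J$ has generation less than $b_v$, the Poisson kernel of $\{|z|<r_{b_v}\}$ at $z_J$ is comparable to $|J|/(|J|^2+|\zeta-\zeta_J|^2)$. Average this over the arcs $J\subset I^*$ of generation $a_w$. The result is $O(1/|I^*|)$ everywhere. It is $O(|I^*|/|\zeta-\zeta_{I^*}|^2)$ when $|\zeta-\zeta_{I^*}|\ge10|I^*|$. So it is at most a constant times the kernel at $z_{I^*}$. Subharmonicity of $|g|^2$ now gives (4.2).

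Second, for $k\ge1$,
$$\int|z^k-z_I^k|^2d\omega_{v,I}\lesssim\theta_v(k)^2,\qquad \theta_v(k)^2:=\min(1,\,k2^{-a_v},\,2^{b_v}/k).\tag{4.3}$$
For a leaf, use $|z-z_I|\lesssim|I|$ on the path, together with $\int|z|^{2k}d\omega_I\lesssim1/(k|I|)$. For other vertices, the integral is at most $4r_{b_v}^{2k}$, and it equals
$$r_{b_v}^{2k}-|z_{I^*}|^{2k}+|z_{I^*}^k-z_I^k|^2\lesssim k2^{-a_v}.$$

Vertices of equal depth are disjoint integer intervals. Summing two geometric series therefore gives, uniformly in $j$ and $k$,
$$\sum_{v\text{ of depth }j}\theta_v(k)\lesssim1.\tag{4.4}$$

**Step 3: a power-bounded shift.** Put $D_0=e_{\rm root}$ and $D_j^2=\sum_{v\text{ of depth }j}d_v^2$ for $j\ge1$. For $0<\eta\le1/(2K)$, let $\mathcal H$ be the completion of the polynomials in the Hilbert norm
$$\|g\|^2=\sum_{j=0}^{W+1}\eta^{2j}D_j(g)^2.$$
Note that $\|1\|=1$. By (4.2) and induction, every $v$ of depth $j\ge1$ satisfies
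$$\alpha_v\le\sum_{i<j}K^{j-i}D_i,\qquad e_v\le\sum_{i\le j}K^{j-i}D_i.\tag{4.5}$$
In particular $\alpha_v(g),e_v(g)\le2\eta^{-W-1}\|g\|$.

Now use the identity
$$z^kg(z)-z_I^kg(z_I)=z^k\big(g(z)-g(z_I)\big)+(z^k-z_I^k)g(z_I).$$
With (4.3), it gives $d_v(z^kg)\le d_v(g)+C\theta_v(k)\alpha_v(g)$. Also $D_0(z^kg)\le D_0(g)$. By (4.4) and (4.5),
$$\eta^jD_j(z^kg)\le\eta^jD_j(g)+C\sum_{i<j}(K\eta)^{j-i}\eta^iD_i(g).$$
By Young's inequality, the operator $S$ of multiplication by $z$ on $\mathcal H$ satisfies $\|S^k\|\le1+C\eta$ for all $k$, with $C$ absolute.

**Step 4: a triangular extension.** Let $\mathcal H'$ be the dual Hilbert space, and let $S'$ be the transpose of $S$. Define $X:\mathcal H\to\mathcal H'$ by
$$(Xg)(h)=\frac n{|F|}\sum_{I\in\mathcal I}|I|\,g_I\,h(z_I).$$
It is bounded by (4.1) and (4.5). Put $\partial(f)=Xf(S)-f(S')X$ and $t=\eta^{2W+3}$. On $\mathcal H'\oplus\mathcal H$ define
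$$T=\begin{pmatrix}S'&t\,\partial(z)\\0&S\end{pmatrix},\qquad\text{so that}\qquad f(T)=\begin{pmatrix}f(S')&t\,\partial(f)\\0&f(S)\end{pmatrix}.$$
Here
$$(\partial(f)g)(h)=\frac n{|F|}\sum_{I\in\mathcal I}|I|\,\big((f-f(z_I))g\big)_I\,h(z_I).$$
For each leaf $v$, the weights $n|I|/|F|$ are the uniform probability on $\mathcal A_v$. Cauchy–Schwarz, (4.1), (4.3) and (4.4) therefore give
$$|(\partial(z^k)g)(h)|\lesssim\sum_{v\text{ leaf}}\theta_v(k)e_v(g)\alpha_v(h)\lesssim\eta^{-2W-2}\|g\|\|h\|.$$
Thus $\|T^k\|\le1+C\eta$ with $C$ absolute. Choose $\eta=\eta(M)$ so that $T\in PB(M)$.

Finally, $(\partial(f)1)(1)=n\Lambda_{\mathcal I}(f)/|F|$. Hence $\|\Lambda_{\mathcal I}\|_M\le|F|/(tn)$, and the lemma holds with $A=\eta^{-5}$. ∎

### Completion of the proof of Theorem 1

Let $N$ be large and put $W=\log^*N$. Let $n$ be the largest power of two with $4(W+1)^2n\le\log N$.

Start with $F_0=\mathbb T$. As long as $|F_i|>1/n$, let $n_i$ be the least power of two that is at least $n\sqrt{|F_i|}$. Apply Lemma 8 to $F_i$ and $n_i$, and remove the resulting arcs to obtain $F_{i+1}$.

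We have $2\le n_i\le n$, so $\log^*n_i\le W$ and $|F_i|\le(1-\frac1{W+1})^i$. The process therefore stops, and
$$\sum_i\sqrt{|F_i|}\le2(W+1).$$

Let $\mathcal I$ be the family of all removed arcs. They are disjoint, and their generations are at most
$$(W+1)\sum_in_i\le4(W+1)^2n\le\log N.$$
So $\#\mathcal I\le N$. Consider the functional
$$\Lambda(f)=f(0)-\sum_{I\in\mathcal I}|I|f(z_I).$$
Since $f(0)=\int f$, it is the sum of the functionals from Lemma 8 and the integral over the final set $F_i$. Therefore
$$\|\Lambda\|_M\le A^W\sum_i\frac{|F_i|}{n_i}+\frac1n<\delta:=\frac{3(W+1)A^W}n.$$
Write $\Lambda(f)=\langle f(T)x,y\rangle$ with $T\in PB(M)$, $\|x\|=1$ and $\|y\|\le\delta$. For large $N$ we have $\delta\le1/2$.

Put $\psi=\prod_{I\in\mathcal I}(z-z_I)$. Let $\widehat T\in PB(M)$ be the operator induced by $T$ on the quotient Hilbert space
$$\overline{\{g(T)x:g\in\mathbb C[z]\}}\ \Big/\ \overline{\{(\psi g)(T)x:g\in\mathbb C[z]\}}.$$
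This space has dimension at most $N$. Since $\psi(\widehat T)=0$, we have $\widehat T^{-1}=g_0(\widehat T)$, where $g_0=(\psi(0)-\psi)/(z\psi(0))$.

For every $g\in g_0+\psi\,\mathbb C[z]$, the polynomial $1-zg$ vanishes at all $z_I$. Hence
$$1=\Lambda(1-zg)\le\delta+M\delta\|g(T)x\|.$$
Taking the infimum over $g$ shows that the quotient is nonzero and that $\|\widehat T^{-1}\|\ge1/(2M\delta)$.

The operator $\widehat T$ is cyclic, so its characteristic polynomial divides $\psi$. Thus
$$|\det\widehat T|\ge\prod_{I\in\mathcal I} e^{-|I|}\ge1/e.$$
Adding an identity block to reach dimension $N$, we conclude that
$$\Sigma_M(N)\ge\frac1{2eM\delta}\gtrsim\frac{\log N}{M(W+1)^3A^W}.$$
This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Let $L=\lfloor\log N\rfloor-1$. Cut $\mathbb T$ into $L$ equal arcs. For $k=1,\dots,L$, cut the $k$th of these into $2^k$ equal arcs $I$, each of measure $t_k=2^{-k}/L$. Let $Z$ be the set of all the points $z_I$. Then $\#Z\le N$ and $\prod|z_I|=1/e$.

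Let $f\in B^0_{\infty,q}$ satisfy $f(0)=1$ and $f|_Z=0$. Put $u(s)=\max_{|z|=e^{-s}}|f'(z)|$, which is nonincreasing in $s$. The Besov norm of $f$ is equivalent to
$$|f(0)|+\|s\,u(s)\|_{L^q((0,1),\,ds/s)}.$$
Integrating $f'$ along the path from $z_I$ gives
$$\int|f|\,d\omega_I\lesssim|I|\,u(|I|)+\frac1{|I|}\int_0^{|I|}s\,u(s)\,ds\lesssim\frac1{|I|}\int_0^{|I|}s\,u(s)\,ds.$$

Apply (4.1) to $f(\rho z)$, sum over $I$ with weights $|I|$, and let $\rho\uparrow1$. Dominated convergence applies because $f$ is a Bloch function and so grows at most logarithmically. We obtain
$$1\le2\sum_I|I|\int|f|\,d\omega_I\lesssim\frac1L\int_0^1s\,u(s)\,w(s)\frac{ds}s,\qquad w(s)=\sum_{k:\,t_k>s}\frac s{t_k}.$$
Here $0\le w\le2$ and $\int_0^1w\,ds/s=L$. Hölder's inequality yields $1\lesssim L^{-1/q}\|f\|_{B^0_{\infty,q}}$. ∎

## 6. Proof of Theorem 3

We again renorm the shift and take a triangular extension. Projections of small relative rank now replace sets of small measure.

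Let $n$ be large. Put $r=n^3$, choose a prime $q\in[n^8,2n^8]$, and put $\kappa=r/q$ and $Q=q^4$.

**Lemma 9.** *There are an integer $p\le Q$, orthogonal projections $\Pi_{k,i}$ of rank $r$ on $\mathbb C^q$, and matrices $V_{k,i}$, for $1\le k\le n$ and $1\le i\le p$, with the following properties.*

1. *$V_{k,i}^*V_{k,i}=V_{k,i}V_{k,i}^*=\Pi_{k,i}$.*
2. *$\|\sum_kc_kV_{k,i_k}\|\le2$ for all indices $i_k$ and all scalars $|c_k|\le1$.*
3. *For each $k$ and all unit vectors $g,h$,*
$$\operatorname{avg}_i\big|\kappa^{-1}\|\Pi_{k,i}g\|^2-1\big|\le\frac2n,\qquad\operatorname{avg}_i\kappa^{-1}|\langle V_{k,i}g,h\rangle|\le\frac2n.$$

*Proof.* For $a,b,x\in\mathbb F_q$ put $u_{a,b}(x)=q^{-1/2}\omega^{ax^2+bx}$, where $\omega$ is a primitive $q$th root of unity. For fixed $a$, these vectors form an orthonormal basis. Gauss sums give $|\langle u_{a,b},u_{a',b'}\rangle|=q^{-1/2}$ for $a\ne a'$.

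The values $x_1+x_2$ and $x_1^2+x_2^2$ determine the unordered pair $\{x_1,x_2\}$. Expanding the fourth power therefore gives
$$\sum_{a,b}|\langle g,u_{a,b}\rangle|^4\le2\|g\|^4.\tag{6.1}$$

Choose disjoint sets $A_1,\dots,A_n\subset\mathbb F_q$ of size $\lfloor q/n\rfloor$. For an index $i=(a,s,t,c)$ with $a\in A_k$, $s,c\in\mathbb F_q$ and $t\in\mathbb F_q\setminus\{0\}$, put
$$B=\{s+t,\dots,s+rt\},\qquad\Pi_{k,i}=\sum_{b\in B}u_{a,b}u_{a,b}^*,\qquad V_{k,i}=\sum_{b\in B}\omega^{cb}u_{a,b}u_{a,b}^*.$$
Property 1 is clear. The $nr$ vectors occurring in property 2 have a Gram matrix of norm at most $1+nr/\sqrt q\le2$, which proves that property.

For uniformly random $(s,t)$, a given point lies in $B$ with probability $\kappa$. Two given distinct points both lie in $B$ with probability $\frac{r(r-1)}{q(q-1)}\le\kappa^2$. So $\kappa^{-1}\|\Pi_{k,i}g\|^2$ has mean 1. By (6.1), its variance is at most
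$$\kappa^{-1}\operatorname{avg}_{a\in A_k}\sum_b|\langle g,u_{a,b}\rangle|^4\le\frac qr\cdot\frac{4n}q=\frac4{n^2}.$$
Averaging first over $c$, the mean square of $\kappa^{-1}|\langle V_{k,i}g,h\rangle|$ equals
$$\kappa^{-1}\operatorname{avg}_{a\in A_k}\sum_b|\langle g,u_{a,b}\rangle|^2|\langle h,u_{a,b}\rangle|^2.$$
By Cauchy–Schwarz, this is also at most $4/n^2$. Property 3 follows. ∎

**Step 1: two estimates.** For $1\le k\le n$, cut $\mathbb T$ into $Q^{4k-3}$ equal *$k$-cells*, and cut each cell into $p$ equal arcs. Let $V_k(\zeta)=V_{k,i}$ and $\Pi_k(\zeta)=\Pi_{k,i}$ on the $i$th arc of each cell.

Put $\rho_k=\exp(-Q^{-4k})$ for $0\le k\le n$. For a scalar, vector or matrix function $g$, let $g_k(\zeta)$ be its harmonic extension at $\rho_k\zeta$, and let $d_kg=g_k-g_{k-1}$. Parseval's identity gives $\sum_k\|d_kg\|_2^2\le\|g\|_2^2$.

Let $f$ be a scalar polynomial with $\|f\|_\infty\le1$. For analytic $g\in L^2(\mathbb C^q)$,
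$$d_k(fg)=f_k\,d_kg+d_kf\cdot g_{k-1}.\tag{6.2}$$
Hence $\sum_k\|d_kf\cdot g_{k-1}\|_2^2\le4\|g\|_2^2$. Using $\bar f$, we get the same bound for antianalytic $g$.

We claim that, if each of $g,h$ is analytic or antianalytic, then
$$\kappa^{-1}\sum_k\|d_kf\cdot\Pi_kg_{k-1}\|_2^2\lesssim\|g\|_2^2,\tag{6.3}$$
$$\kappa^{-1}\sum_k\int|\langle V_kg_{k-1},h_{k-1}\rangle|\lesssim\|g\|_2\|h\|_2.\tag{6.4}$$

Let $\tilde g_{k-1}$ be obtained by averaging $g_{k-1}$ over the $k$-cells. Since $\sup_{j\geq0} j\rho_{k-1}^j\le Q^{4k-4}$, Poincaré's inequality gives $\|g_{k-1}-\tilde g_{k-1}\|_2\lesssim\|g\|_2/Q$. As $n/\kappa\le Q$, we may pass between $g_{k-1},h_{k-1}$ and their averages in both estimates.

Apply property 3 of Lemma 9 on each cell, using $|d_kf|\le2$. This gives
$$\kappa^{-1}\|d_kf\cdot\Pi_k\tilde g_{k-1}\|_2^2\le\|d_kf\cdot\tilde g_{k-1}\|_2^2+\frac8n\|g\|_2^2,$$
$$\kappa^{-1}\int|\langle V_k\tilde g_{k-1},\tilde h_{k-1}\rangle|\le\frac2n\|g\|_2\|h\|_2.$$
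Summing over $k$ proves (6.3) and (6.4).

**Step 2: the operator.** Let $0<\eta<1$. Let $\mathcal H_+$ and $\mathcal H_-$ be the spaces of analytic and antianalytic functions in $L^2(\mathbb C^q)$, both including the constants. Give them the equivalent Hilbert norm
$$\|g\|_*^2=\|g\|_2^2+\eta^2\kappa^{-1}\sum_k\|\Pi_kd_kg\|_2^2.$$
Let $S_+$ be multiplication by $\zeta$ on $\mathcal H_+$, and $S_-$ multiplication by $\bar\zeta$ on $\mathcal H_-$. Then $f(S_-^*)$ is the adjoint of multiplication by $\bar f$. By (6.2) and (6.3), both $f(S_+)$ and $f(S_-^*)$ have norm at most $1+C\eta$.

Put $\nu_k=Q^{4k-1}$, and define a bounded operator $X:\mathcal H_+\to\mathcal H_-$ by
$$\langle Xg,h\rangle_*=\kappa^{-1}\sum_k\int\bar\zeta^{2\nu_k}\langle V_kg_k,h_{k-1}\rangle.$$
Then $\partial(f)=Xf(S_+)-f(S_-^*)X$ satisfies
$$\langle\partial(f)g,h\rangle_*=\kappa^{-1}\sum_k\int\bar\zeta^{2\nu_k}\,d_kf\,\langle V_kg_k,h_{k-1}\rangle.\tag{6.5}$$

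Split $g_k=g_{k-1}+d_kg$. The first part is controlled by (6.4). For the second, use $V_k=\Pi_kV_k\Pi_k$, Cauchy–Schwarz, and (6.3) for $h$. We get $\|\partial(f)\|\lesssim1/\eta$. Consequently
$$T=\begin{pmatrix}S_-^*&\eta^2\partial(z)\\0&S_+\end{pmatrix}$$
satisfies $\|f(T)\|\le(1+C\eta)\|f\|_\infty$ for all polynomials $f$, with $C$ absolute. Fix $\eta=\eta(M)$ with $1+C\eta\le M$.

**Step 3: a matrix polynomial.** Let $\overline{V_k}$ be the entrywise conjugate of $V_k$, and let $\mathcal F_\nu$ be the Fejér kernel of degree $\nu$. Put
$$P^{(k)}=\zeta^{2\nu_k}\,(\mathcal F_{\nu_k}*\overline{V_k}),\qquad P=\sum_{k=1}^nP^{(k)}.$$
Property 2 of Lemma 9 and convexity give $\|P\|_\infty\le2$. Each $P^{(k)}$ has norm at most 1 and frequencies in $[\nu_k,3\nu_k]$.

For $l\le k$, Bernstein's inequality gives $\|P^{(l)}(\rho_k\,\cdot)-P^{(l)}\|_\infty\le3/Q$. For $l>k$, the Schwarz lemma gives $\|P^{(l)}(\rho_k\,\cdot)\|_\infty\le e^{-Q^3}$. Hence $\|d_kP-P^{(k)}\|_\infty\lesssim n/Q$.

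The function $V_k$ is constant on arcs of measure at least $Q/\nu_k$. Therefore
$$\int\|V_k(e^{it}\zeta)-V_k(\zeta)\|\lesssim\min(1,|t|\nu_k/Q).$$
Integrating against the Fejér kernel and combining with the previous estimate, we get
$$\int\|\bar\zeta^{2\nu_k}d_kP-\overline{V_k}\|\lesssim\frac{n+\log Q}Q.\tag{6.6}$$

Let $e_1,\dots,e_q$ be the standard basis of $\mathbb C^q$, regarded as constant functions. They have $\|e_x\|_*=1$. By (6.5),
$$\frac1q\sum_{x,y}\langle\partial(P_{xy})e_y,e_x\rangle_*=\frac1r\sum_k\int\bar\zeta^{2\nu_k}\sum_{x,y}(d_kP)_{xy}(V_k)_{xy}=n(1+o(1)).$$
The last equality follows from (6.6), because the trace norm and the squared Hilbert–Schmidt norm of $V_k$ both equal $r$.

So, for large $n$, there are unit vectors $\xi,\xi'\in(\mathcal H_-\oplus\mathcal H_+)^q$ with
$$|\langle P(T)\xi,\xi'\rangle|\ge\eta^2n/2,\qquad\text{where }P(T)=[P_{xy}(T)].$$

**Step 4: finite dimension.** Put $D=Q^{4n}\ge\deg P$. Let $J$ be the nilpotent Jordan block of size $D^2$. Dilating $J$ to the bilateral shift gives
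$$\|f(T\otimes J)\|\le\sup_{|\zeta|=1}\|f(\zeta T)\|\le M\|f\|_\infty.$$
The unit vector $v$ with equal coordinates satisfies $\langle J^jv,v\rangle=1-j/D^2$ for $0\le j\le D$. The coefficients of $P$ have norm at most 2. Hence
$$|\langle P(T\otimes J)(\xi\otimes v),\xi'\otimes v\rangle|\ge\eta^2n/2-2M.$$

Let $T_0$ be the restriction of $T\otimes J$ to the invariant subspace generated by the $q$ components of $\xi\otimes v$. This subspace has dimension at most $qD^2=2^{O(n\log n)}$, and $\|P(T_0)\|\ge\eta^2n/2-2M$.

Given a large $N$, choose $n\asymp\log N/\log\log N$ with $qD^2\le N$. Add a zero block to $T_0$ to obtain an $N\times N$ matrix $T_1$, still polynomially bounded with constant $M$. The matrix-valued von Neumann inequality, a consequence of Sz.-Nagy's dilation theorem, gives
$$\eta^2n/2-2M\le\|P(T_1)\|\le\operatorname{Sim}(T_1)\,\|P\|_\infty\le2\operatorname{Sim}(T_1).$$
This proves Theorem 3. ∎

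## References

[BHKZ] A. Baranov, M. Hartz, I. Kayumov, R. Zarouf, *Analytic capacities in Besov spaces*, arXiv:2401.00235.

[Bo] J. Bourgain, *On the similarity problem for polynomially bounded operators on Hilbert space*, Israel J. Math. 54 (1986), 227–241.

[Fo] S. R. Foguel, *A counterexample to a problem of Sz.-Nagy*, Proc. Amer. Math. Soc. 15 (1964), 788–790.

[GJ] J. B. Garnett, P. W. Jones, *BMO from dyadic BMO*, Pacific J. Math. 99 (1982), 351–371.

[HSZ] S. Houache, O. Szehr, R. Zarouf, *Schäffer's matrix inequality: the exact asymptotic constant*, arXiv:2608.20217.

[Le] A. Lebow, *A power-bounded operator that is not polynomially bounded*, Michigan Math. J. 15 (1968), 397–399.

[Ni] N. K. Nikolski, *Condition numbers of large matrices, and analytic capacities*, St. Petersburg Math. J. 17 (2006), 641–682.

[Pe] V. V. Peller, *Estimates of functions of power bounded operators on Hilbert spaces*, J. Operator Theory 7 (1982), 341–372.

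[Pi] G. Pisier, *A polynomially bounded operator on Hilbert space which is not similar to a contraction*, J. Amer. Math. Soc. 10 (1997), 351–369.

[Sc] J. J. Schäffer, *Norms and determinants of linear mappings*, Math. Z. 118 (1970), 331–339.

[St] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.

[Sw] F. L. Schwenninger, *Functional calculus estimates for Tadmor–Ritt operators*, arXiv:1507.00049.

[Vi] P. Vitse, *A band limited and Besov class functional calculus for Tadmor–Ritt operators*, Arch. Math. 85 (2005), 374–385.

[WF] W. K. Wootters, B. D. Fields, *Optimal state-determination by mutually unbiased measurements*, Ann. Physics 191 (1989), 363–381.
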